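\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\Ql}{\overline{\Q}_\ell}
\newcommand{\Zl}{\overline{\Z}_\ell}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fr}{Fr}
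\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Art}{Art}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Hck}{Hck}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\diag}{diag}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\title[Horizontal distribution relations at arbitrary level]{Horizontal Distribution Relations for Special Cycles on Shimura Varieties: Arbitrary Level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Boumasmoud, Brooks and Jetchev showed that, at a split place of hyperspecial level, the Hecke polynomial evaluated at Frobenius sends the basic special cycle for $\U(2,1)\times\U(1,1)$ to a trace. With the residue characteristic inverted, we prove such a relation for $\U(n,1)\times\U(n-1,1)$ at every finite place, for every level and every special cycle. The Hecke polynomial now has coefficients in the Bernstein center. The relation holds for every embedding of Shimura data in the arithmetic middle dimension, relative to a character determined by the embedding. It comes from a self-intersection formula over the stack of $G$-bundles on the Fargues--Fontaine curve. For unitary groups we also show that the Hecke polynomial can be replaced by the exact Euler factor of a generic representation at split places, but not at inert places.
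\end{abstract}

\maketitle

\section{Introduction}

\subsection{Special cycles on Shimura varieties}
An embedding of Shimura data produces algebraic cycles over abelian extensions of the reflex field, Heegner points being the first example. To make an Euler system out of them one needs a horizontal distribution relation, which compares the Hecke action with a Galois trace. For $\U(1,1)\subset\U(2,1)\times\U(1,1)$, Boumasmoud, Brooks and Jetchev \cite[Theorem C]{BBJ} proved the relation
\begin{equation}\label{eq:bbj}
H_w(\Fr_w)\,\xi_0=\Tr_{E(\tau)_w/E(1)_w}\xi
\end{equation}
at a split place $\tau$ of hyperspecial level. Here $H_w$ is the Hecke polynomial and $\xi_0$ is the basic cycle. The inert case is due to Jetchev \cite{Jet}. The authors of \cite{BBJ} expected a similar relation for other embeddings, and they left open the local theory at non-maximal level.

Boumasmoud \cite{Bou} extended \eqref{eq:bbj} to unitary groups of any rank, and Zhao \cite{Zha} to general embeddings at places where the group splits. These papers let Hecke operators act by a formal rule, which Shah \cite{Sha1} has distinguished from the geometric action of Hecke correspondences. Relations for the geometric action were proved by Graham and Shah \cite{GS}, Lai and Skinner \cite{LS}, Shah \cite{Sha2}, and, for a class of spherical pairs, Cai, Fan and Lai \cite{CFL}. In all of these horizontal relations the level at $\tau$ is hyperspecial. We remove the hypotheses on the level, on the place and on the cycle, for both actions. The results are Theorems A, B and C.

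We first set up notation. Let $H\subset G$ be connected reductive groups over a totally real field $F$, and let $\det\colon H\to T=H/H^{\mathrm{der}}$ be the quotient map. Boldface denotes restriction of scalars to $\Q$. Let $(\bH,Y)\subset(\bG,X)$ be an embedding of Shimura data that is trivial at all real places of $F$ but one. Every embedding has this form with $F=\Q$. Let $\mu$ be the resulting cocharacter of $H$, with the sign fixed in Section~\ref{sec:galois}, and let $E\supset F$ be the field of definition of its conjugacy class. Fix a finite place $w$ of $E$, lying over the place $\tau$ of $F$ and the prime $p$. Let $K=K_\tau K^\tau\subset\bG(\A_f)$ be compact and open, with no condition on $K_\tau\subset G_\tau=G(F_\tau)$.

A \emph{special cycle} is an element $\xi$ of $\Z[1/p][\Omega_K]$, where
\[
\Omega_K=\bH(\A_f)\backslash\bigl(\bG(\A_f)/K\times\bT(\A_f)\bigr).
\]
Section~\ref{sec:prelim} recalls the algebraic cycle $\cZ(\xi)$ on $\Sh_K(\bG,X)$, the two Hecke actions, and the action of $\bT(\A_f)$ through which the Weil group $\cW_w$ of $E_w$ acts. For a compact subgroup $U\subset\bT(\A_f)$ and an open subgroup $U'\subset U$, put $\Tr_{U/U'}=\sum_{u\in U/U'}u$. This operator is defined on $U'$-invariant cycles.

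In the \emph{unitary case}, $E/F$ is a CM extension and $W\subset V$ are hermitian spaces of dimensions $n\ge1$ and $n+1$. They have signatures $(n-1,1)$ and $(n,1)$ at one real place and are definite at the others. We take $H=\U(W)$ and $G=\U(V)\times\U(W)$, so that $T=\U(1)$. For an ideal $\fc$ of $\cO_F$, put $\cO_\fc=\cO_F+\fc\cO_E$ and $U(\fc)=\{\bar x/x:x\in\widehat\cO_\fc^\times\}$. We say that $\xi$ has \emph{conductor dividing $\fc$} if $U(\fc)$ fixes it. Then $\cZ(\xi)$ is defined over the class field $E(\fc)$ of $E^\times\widehat F^\times\widehat\cO_\fc^\times$.

\subsection{Hecke polynomial}
Let $\fZ$ be the Bernstein center of $G_\tau$ with coefficients in $\Z[1/p]$. It maps to the center of the Hecke algebra of every level. Fargues and Scholze \cite{FS} attach a semisimple parameter $\varphi_\pi$ to each irreducible representation $\pi$ of $G_\tau$. Let $r_\mu$ be Langlands' representation of $\widehat G\rtimes\cW_w$ of extreme weight $\mu$, and put
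\[
\rho_\pi=(r_\mu\circ\varphi_\pi|_{\cW_w})\otimes|\cdot|^{-\dim X/2}.
\]
For $a\in\Z[\cW_w]$ there is a unique polynomial $H_a(z)\in\fZ[z]$ that acts on every $\pi$ as $\det(z-\rho_\pi(a))$; see Proposition~\ref{prop:det}. If $K_\tau$ is hyperspecial and $a=\Fr_w$ is a geometric Frobenius, the image of $H_a$ in the spherical Hecke algebra is the polynomial $H_w$ of \eqref{eq:bbj}. Since $a$ acts on special cycles and commutes with Hecke operators, $H_a(a)$ is an operator on special cycles.

\subsection{Horizontal distribution relation}
The next two theorems hold for the formal and for the geometric Hecke action.

\begin{thmx}\label{thmA}
In the unitary case, let $\tau$ be any finite place and $K_\tau$ any compact open subgroup. Let $a\in\Z[\cW_w]$ and $m\geq1$. For every special cycle $\xi$ of conductor dividing $\fc$ there is a special cycle $\xi'$ of conductor dividing $\fc\tau^m$ such that
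\[
H_a(a)\,\xi=\Tr_{U(\fc)/U(\fc\tau^m)}\xi'.
\]
In particular $\cZ(H_a(a)\xi)$ is a trace from $E(\fc\tau^m)$ to $E(\fc)$. If the left side has coefficients in $\Z$ and the index is prime to $p$, then $\xi'$ can be taken with coefficients in $\Z$.
\end{thmx}

Relation \eqref{eq:bbj} is the case where $n=2$, $\tau$ is split, $K_\tau$ is hyperspecial, $\xi=\xi_0$, $a=\Fr_w$ and $m=1$. If $\tau$ divides $\fc$ or ramifies in $E$, the index is a power of $p$ and the statement is trivial. We prove nothing about divisibility by $p$, which belongs to the study of vertical relations.

Theorem~\ref{thmA} is a case of a general result. Suppose that $\dim X=2\dim Y+1$, so that Abel--Jacobi classes of special cycles involve the middle cohomology of $\Sh_K(\bG,X)$. The flag variety of $(H,\mu)$ has dimension $\dim Y$, and its normal bundle in the flag variety of $(G,\mu)$ has rank $\dim Y+1$. The equivariant integral of the top Chern class of this bundle is therefore the first Chern class of a character $\nu$ of $H$. We call $\nu$ the \emph{self-intersection character}. It is defined over $E$, so it induces
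\[
\nu_w\colon\bT(\A_f)\to T(F_\tau)\to E_w^\times .
\]

\begin{thmx}\label{thmB}
Suppose that $\dim X=2\dim Y+1$. Let $U\subset\bT(\A_f)$ be a compact subgroup, and let $U'\subset U$ be an open subgroup containing $U\cap\ker\nu_w$. For every $a\in\Z[\cW_w]$ and every $U$-invariant special cycle $\xi$, there is a $U'$-invariant special cycle $\xi'$ with
\[
H_a(a)\,\xi=\Tr_{U/U'}\xi'.
\]
\end{thmx}

For example, $U$ can be the image of the inertia group at $w$. The groups may be ramified or not quasi-split at $\tau$, and $H\backslash G$ need not be spherical. Section~\ref{sec:sharp} shows that the conclusion can fail if the condition on $\ker\nu_w$ is dropped, and that it can fail for embeddings with $\dim X>2\dim Y+1$.

\subsubsection{Application to Euler systems}
Theorem~\ref{thmA} gives a norm-compatible family in which the places dividing the level need not be excluded.

\begin{cor}\label{cor:ES}
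In the unitary case, let $K=\prod_\tau K_\tau$ be neat and let $\ell$ be a prime. For each $\tau\nmid\ell$ choose $w\mid\tau$ and $a_\tau\in\Z[\cW_w]$. Let $\xi\in\Z_{(\ell)}[\Omega_K]$ have conductor dividing $\fc$. Then there are $\Z_{(\ell)}$-cycles $y_\fm$ over $E(\fc\fm)$, indexed by all ideals $\fm$ prime to $\ell$, such that $y_1=\cZ(\xi)$ and
\[
\Tr_{E(\fc\fm\tau)/E(\fc\fm)}y_{\fm\tau}=
\begin{cases}H_{a_\tau}(a_\tau)\,y_\fm&\text{if }\tau\nmid\fm,\\ y_\fm&\text{if }\tau\mid\fm.\end{cases}
\]
\end{cor}

\subsection{Exact Euler factors}
Let $I_w\subset\cW_w$ be the inertia group, and let $a$ be $\Fr_w$ times a sum of representatives for the finite group $\rho_\pi(I_w)$. On cycles fixed by $I_w$, the operator $H_a(a)$ specializes at $\pi$ to the characteristic polynomial of Frobenius on $\rho_\pi^{I_w}$, evaluated at $\Fr_w$, up to powers of $\Fr_w$ and of $\#\rho_\pi(I_w)$. One would like to remove this integer and to take monodromy into account, that is, to have a relation with the Euler factor of $\pi$ itself.

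Consider the unitary case with $\tau$ unramified in $E$, and fix $\ell\ne p$. Let $q$ be the residue cardinality of $F_\tau$, and let $U_0\supset U_1$ be the components at $\tau$ of $U(1)\supset U(\tau)$. Put $H^1=H^{\mathrm{der}}(F_\tau)$. A \emph{local cycle} is a finitely supported function $H^1\backslash G_\tau/K_\tau\to\Zl$. Let $\pi$ be an irreducible $\Ql$-representation. Two local cycles are \emph{$\pi$-equivalent} if they have the same periods
\begin{equation}\label{eq:period}
\int_{H^1\backslash G_\tau}\xi(g)\,\lambda(gv)\,dg
\end{equation}
for all $v\in\pi^{K_\tau}$ and all linear forms $\lambda$ on $\pi$ that transform under $H(F_\tau)$ by a character. For the geometric action, these periods determine the class of a cycle in the corresponding isotypic part of $\Ql$-cohomology.

\begin{thmx}\label{thmC}
\textup{(i)} Let $\tau$ be split and $\pi=\pi_V\boxtimes\pi_W$ generic. Write $L(s+\frac12,\pi_V\times\pi_W)=P_\pi(q^{-s})^{-1}$, and suppose that $P_\pi\in\Zl[z]$. For every $K_\tau$ and every $U_0$-invariant local cycle $\xi$, the cycle $P_\pi(\Fr_w)\xi$ is $\pi$-equivalent to a cycle $\Tr_{U_0/U_1}\xi'$.

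\textup{(ii)} The analogous statement is false at inert places. Let $n=1$, suppose that $W$ and $W^\perp$ have self-dual lattices at the inert place $\tau$, and let $\ell$ be an odd prime dividing $q+1$. Then there are a level $K_\tau$, a supercuspidal $\pi$ with Euler factor $1$, and a $U_0$-invariant local cycle that is not $\pi$-equivalent to any cycle $\Tr_{U_0/U_1}\xi'$.
\end{thmx}

\subsection{Organization of the paper}
Section~\ref{sec:prelim} describes the actions on special cycles and computes $\nu$. Section~\ref{sec:hecke} constructs the Hecke polynomial and records a Cayley--Hamilton identity, following V.~Lafforgue \cite[\S7]{Laf} and Koshikawa \cite{Kos}. Section~\ref{sec:local} contains the main argument. We factor cup product with $c_1(\nu)$, on functions on $H\backslash G$, through a complex to which that identity applies. Restriction to a finite cyclic subgroup then gives a congruence. Theorems A and B are deduced in Section~\ref{sec:cycles}, and Theorem C is proved independently in Section~\ref{sec:euler}.

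Several ingredients come from earlier work. The sheaf used in Section~\ref{sec:local} is a version of the period sheaf of \cite{BZSV}, and the two maps in the factorization are analogues of the special cohomological correspondences used over function fields by Liu and Wang \cite{LW,Wan}. The passage from $G$ to $G\times T$ is taken from \cite{Loe,GS}. The description of integral cycles by functions, and the reduction of a trace relation to a divisibility, appear in \cite{LS,CFL,Sha2}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Special cycles and Hecke operators}
An element $h\in\bH(\A_f)$ sends $(g,t)$ to $(hg,\det(h)t)$. Write $[g,t]$ for the class in $\Omega_K$, and put $K_g=\bH(\A_f)\cap gKg^{-1}$. The group $\bT(\A_f)$ acts by $u[g,t]=[g,u^{-1}t]$, so that $\det(h)[g,1]=[hg,1]$. The stabilizer of $[g,t]$ is the open subgroup $\det K_g$. We regard special cycles also as finitely supported functions on $\Omega_K$.

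A function $\phi$ in the Hecke algebra of $(G_\tau,K_\tau)$ acts on special cycles in two ways:
\begin{align*}
\text{formal action:}&&\phi\cdot[g,t]&=\sum_{y\in G_\tau/K_\tau}\phi(y)\,[gy,t],\\
\text{geometric action:}&&(\phi\cdot\xi)[g,t]&=\sum_{y\in G_\tau/K_\tau}\phi(y^{-1})\,\xi[gy,t].
\end{align*}
An element $\fz\in\fZ$ acts through $\phi=\fz\cdot\mathbf 1_{K_\tau}$. The first action is the one used in \cite{BBJ}.

Theorems A and B are identities in $\Z[1/p][\Omega_K]$. To pass to algebraic cycles, assume that $K$ is neat and that the rational points of $\bT$ and of the center of $\bG$ are discrete in the finite adelic points. The second condition holds in the unitary case. The space
\[
\mathcal M_K=\bH(\Q)\backslash\bigl(Y\times\bG(\A_f)/K\bigr)
\]
is the disjoint union of the varieties $\Sh_{K_g}(\bH,Y)$ for $g\in\bH(\A_f)\backslash\bG(\A_f)/K$, each of which is finite over $\Sh_K(\bG,X)$. Give the component through $[y,g]$ the multiplicity $\sum_{t\in\bT(\Q)}\xi[g,t]$, and let $\cZ(\xi)$ be the push-forward of the resulting cycle. In the unitary case, $\cZ([g,1])$ is the cycle $\cZ_K(g)$ of \cite{BBJ}.

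For $K'\subset K$, both $\mathcal M_{K'}\to\mathcal M_K$ and $\Sh_{K'}\to\Sh_K$ are coverings with fiber $K/K'$, so the square that they form is cartesian. Pull-back and push-forward of cycles therefore correspond to inclusion of functions and to summation over $K/K'$. Thus $\cZ$ carries the geometric action to the action of Hecke correspondences.

\subsection{Galois action}\label{sec:galois}
Let $\Art$ send uniformizers to geometric Frobenius elements. On the Shimura varieties of $\bT$, the element $\Art(x)$ acts as multiplication by
\[
\rec(x)=N_{E/F}(\det\mu(x)).
\]
This formula fixes our choice between the Hodge cocharacter and its inverse. In the unitary case we follow \cite{BBJ}, where $\rec(x)=\bar x/x$, so that $\mu(z)=\diag(z^{-1},1,\dots,1)$. Functoriality of canonical models for $\det\colon\bH\to\bT$ gives
\[
\Art(x)\,\cZ(\xi)=\cZ(\rec(x)\xi).
\]
Accordingly, $\gamma\in\cW_w$ acts on special cycles through $\rec(\gamma):=\rec(\Art^{-1}\gamma)\in T(F_\tau)$.

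\subsection{The self-intersection character}\label{sec:nu}
We work over an algebraically closed field. The weights of $\mu$ on the Lie algebras $\fh\subset\fg$ lie in $\{-1,0,1\}$. Write $\fh_i\subset\fg_i$ for the weight spaces, and assume from now on that
\[
\dim\fh_1=d,\qquad\dim\fg_1=2d+1.
\]
Let $M\subset H$ be the centralizer of $\mu$. Let $P^\pm\subset H$ and $P_G^\pm\subset G$ be the parabolic subgroups with Lie algebras $\fh_0+\fh_{\pm1}$ and $\fg_0+\fg_{\pm1}$. The normal bundle of $H/P^-$ in $G/P_G^-$ is attached to the representation
\[
\fn=\fg/(\fh+\fg_0+\fg_{-1})=\fg_1/\fh_1
\]
of $P^-$. The unipotent radical lowers $\mu$-weights, so it acts trivially, and $\fn$ is inflated from $M$.

The integral of $c_{d+1}(\fn)$ over $H/P^-$ lies in $\mathrm{CH}^1_H(\mathrm{pt})=X^*(H)$, and this is $\nu$. Choose a maximal torus of $M$, and let $\mathfrak W_M\subset\mathfrak W_H$ be the Weyl groups. In additive notation, the localization formula \cite{EG} reads
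\begin{equation}\label{eq:nu}
\nu=\sum_{\sigma\in\mathfrak W_H/\mathfrak W_M}\sigma\left(\frac{\text{product of the weights of }\fn}{\text{product of the weights of }\fh_1}\right).
\end{equation}
The weights of $\fh_{-1}$ and $\fg_{-1}$ are the negatives of those of $\fh_1$ and $\fg_1$. Hence replacing $\mu$ by $\mu^{-1}$ replaces $\nu$ by $-\nu$. For the same reason, if we inflate $\fn$ to $P^+$, then
\begin{equation}\label{eq:plus}
\int_{H/P^+}c_{d+1}(\fn)=(-1)^d\nu .
\end{equation}

Consider the unitary case, with the cocharacter $\diag(z,1,\dots,1)$. The weights of $\fh_1$ are $t_1-t_j$ for $2\le j\le n$, and the weights of $\fn$ are these together with $t_1$. So \eqref{eq:nu} gives $t_1+\dots+t_n$. With our sign of $\mu$, this means that $\nu=\det^{-1}$.

Here are three more examples, each up to sign. For the pair $\U(n)\times\U(n)\subset\U(2n)$ of \cite{GS}, formula \eqref{eq:nu} is the sum of the finite residues of $\prod_j(z-u_j)/(z-t_j)$, so $\nu$ is the ratio of the two determinants. Setting $u_j=0$ gives $\nu=\det$ for $\U(n)\subset\U(2n)$. For the pair $\U(n)\subset\mathrm{SO}(2n+1)$ studied in \cite{Zha}, it is half the sum of the finite residues of $\prod_j(z+t_j)/(z-t_j)$, so again $\nu=\det$.

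\section{The Hecke Polynomial at Arbitrary Level}\label{sec:hecke}

This section and the next are local. Let $k/k_0$ be a finite extension of $p$-adic fields. Let $\cW$ be the Weil group of $k$, let $q_k$ be its residue cardinality, and let $C$ be a completed algebraic closure. The cyclotomic character $|\cdot|$ of $\cW$ takes values in $q_k^\Z$. Let $H\subset G$ be connected reductive groups over $k_0$, and let $\mu$ be a cocharacter as in Section~\ref{sec:nu} whose $H$-conjugacy class is defined over $k$. Write $\fZ$ for the Bernstein center of $G(k_0)$ over $\Z[1/p]$. For a prime $\ell\ne p$, let $R$ be the ring of integers of $\Q_\ell(\sqrt p)$, and let $\Lambda=R/\ell^m$ for some $m$.

\subsection{Results of Fargues and Scholze}
We use the following facts from \cite{FS}.

\begin{itemize}
\item[(F1)] Let $\Bun_G$ be the stack of $G$-bundles on the Fargues--Fontaine curve of $k_0$. Its semistable locus is open and is a disjoint union of classifying stacks, one of which is the locus $j\colon BG(k_0)\to\Bun_G$ of geometrically trivial bundles. The category $D_{\text{\'et}}(BG(k_0),\Lambda)$ is the derived category of smooth representations. For both $BG(k_0)$ and $\Bun_G$, pull-back to the product with $\Spd C$ is an equivalence on $D_{\text{\'et}}$ \cite[III.2.4, III.4.5, V.1.1, V.2.3]{FS}.

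\item[(F2)] Let $\Hck_G\to\Spd C$ be the stack of modifications $\mathcal E_1\dashrightarrow\mathcal E_2$ of type $\mu$ at the untilt. Its projections $p_1,p_2$ to $\Bun_G$ are invariant under a natural action of $\cW$. Put $\mathsf T_\mu=Rp_{2*}p_1^*$. On $D_{\text{\'et}}(\Bun_G,\Lambda)$, the Hecke operator of $r_\mu$, with its $\cW$-action, is $\mathsf T_\mu[2d+1](d+\frac12)$ \cite[IX.2, IX.3]{FS}.

\item[(F3)] Let $\gamma_1,\dots,\gamma_r\in\cW$, and let $\mathcal X=\widehat G^r/\widehat G$ be the stack over $R$ of parameters for the free group on these letters. The thick subcategory of $\mathrm{Perf}(\mathcal X)$ generated by representations of $\widehat G$ acts $R$-linearly on sheaves on $\Bun_G$. The bundle attached to $r_\mu$, with its automorphisms $\gamma_i$, acts as the Hecke operator of $r_\mu$, with its automorphisms $\gamma_i$. There is no condition on $\ell\ne p$ (\cite[X.3.1, X.3.3]{FS}; see also \cite[\S\S2--3]{Kos}).

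\item[(F4)] In particular, a function on $\mathcal X$ gives an endomorphism of the identity functor, and through $j_!$ an element of the Bernstein center over $R$. This element acts on an irreducible $\Ql$-representation $\pi$ by the value of the function at $\varphi_\pi$. The map $\pi\mapsto\varphi_\pi$ is the usual semisimple correspondence for tori and for $\GL_n$. It is compatible with products, contragredients, parabolic induction, and homomorphisms inducing isomorphisms of adjoint groups \cite[IX.4, I.9.6]{FS}.
\end{itemize}

We normalize $\varphi_\pi$ so that for tori it is given by $\Art$. Changing this normalization, or the direction in which the type of a modification is measured, exchanges $\mu$ and $\mu^{-1}$ in (F2). That only inverts $\nu$, so it has no effect on the arguments below.

\subsection{The determinant and the Cayley--Hamilton identity}
As before, put $\rho_\pi=(r_\mu\circ\varphi_\pi)\otimes|\cdot|^{-d-1/2}$.

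\begin{prop}\label{prop:det}
Let $\gamma_1,\dots,\gamma_r\in\cW$.

\textup{(i)} There is a unique polynomial $\bD(\sum x_i\gamma_i)\in\fZ[x_1,\dots,x_r]$ that acts on each irreducible $\Ql$-representation $\pi$ as $\det(\sum x_i\rho_\pi(\gamma_i))$, for every $\ell\ne p$.

\textup{(ii)} Let $\mathcal A\in D_{\text{\textup{\'et}}}(\Bun_G,\Lambda)$, and let $\cS$ be a smooth $\Lambda$-representation of $G(k_0)$. Let $\beta\colon j^*\mathsf T_\mu\mathcal A\to\cS[-2d]$ satisfy $\beta\circ\gamma=|\gamma|^{-d}\beta$ for all $\gamma\in\cW$. If $x_i\in\fZ$ and $\sum x_i=0$, then
\[
\bD\Bigl(\sum x_i|\gamma_i|^d\gamma_i\Bigr)\circ\beta=0.
\]
\end{prop}

\begin{proof}
Consider the endomorphism $\sum x_i|\gamma_i|^{-d-1/2}\gamma_i$ of the bundle in (F3), with the $x_i$ indeterminates. The coefficients of its determinant are functions on $\mathcal X$. By (F4) they give a polynomial over the Bernstein center with coefficients in $R$, with the required values. In characteristic zero these values determine it.

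Replacing $\sqrt p$ by $-\sqrt p$ twists $r_\mu\circ\varphi_\pi$ and $|\cdot|^{-d-1/2}$ by the same character of order at most two, since $\sqrt p$ enters (F2) only through the half Tate twist. So the polynomial does not depend on this choice. By Scholze's theorem \cite[Theorem 1.2]{Sch2}, the map from functions of parameters to the Bernstein center is defined over $\Q(\sqrt p)$ and independent of $\ell$. Our polynomial is therefore defined over $\Q$ and integral at every $\ell\ne p$. This proves (i).

Now apply (F3) to the adjugate of the same endomorphism. We get a polynomial $B(x)$, whose coefficients are endomorphisms of $j^*\mathsf T_\mu\mathcal A$, such that $(\sum x_i\gamma_i)\circ B(x)=\bD(\sum x_i\gamma_i)$. The coefficients of the right side come from endomorphisms of the identity functor, so they commute with $\beta$. Hence
\[
\bD\Bigl(\sum x_i\gamma_i\Bigr)\circ\beta=\Bigl(\sum x_i|\gamma_i|^{-d}\Bigr)\,\beta\circ B(x).
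\]
This is an identity of polynomials with coefficients in $\mathrm{Hom}(j^*\mathsf T_\mu\mathcal A,\cS[-2d])$, which is a $\fZ$-module through $\cS$. Substituting $x_i|\gamma_i|^d\in\fZ$ for the indeterminates gives (ii).
\end{proof}

Thus $\bD(b)\in\fZ$ is defined for every $b\in\fZ[\cW]$. The Hecke polynomial is $H_a(z)=\bD(z\cdot1-a)$. By (F4), $\varphi_\pi$ is the Satake parameter when $\pi$ is unramified, so $H_{\Fr}$ extends the classical Hecke polynomial.

\section{Local Distribution Relations}\label{sec:local}

Let $\Ind$ denote smooth induction from $H(k_0)$ to $G(k_0)$. Thus $\Ind\Z[1/p]$ consists of functions on $H(k_0)\backslash G(k_0)$, and $G(k_0)$ acts by right translation.

\begin{thm}\label{thm:local}
Let $b=\sum x_i\gamma_i\in\fZ[\cW]$ with $\sum x_i=0$. Let $s\in H(k_0)$ have order $\ell^m$ with $\ell\ne p$, and let $f\in\Ind\Z[1/p]$ be fixed by $s$. Then $(\bD(b)f)(1)$ is divisible by the order of $\nu(s)$.
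\end{thm}

We take $\Lambda=R/\ell^m$, and we trivialize Tate twists over $C$ when the action of $\cW$ is not involved.

We will use algebraic cohomology classes on v-stacks in the following way. If an algebraic group $A$ over $C$ acts on a variety $Z$, the equivariant \'etale cohomology of $Z$, with or without supports, is that of the simplicial scheme $A^\bullet\times Z$. Pull-back to the associated simplicial diamond maps it to the cohomology of $[Z^\diamond/A^\diamond]$. This map is functorial in $(A,Z)$ and respects products. It is an isomorphism if $A$ is finite and $Z$ is proper \cite[Theorem 3.7.2]{Hub}.

\subsection{Modifications of $H$-bundles}
Let $\iota\colon\Bun_H\to\Bun_G$ be the natural map, and put
\[
\cY'=\Bun_H\times_{\iota,\Bun_G,p_1}\Hck_G .
\]
This stack classifies an $H$-bundle $\mathcal E_1$ together with a modification $\mathcal E_2$ of the induced $G$-bundle. Let $\cY\subset\cY'$ be the open substack where $\mathcal E_2$ is geometrically trivial. Let $\cY_H\subset\Hck_H$ be the open substack where $\mathcal E_2$ is geometrically trivial as an $H$-bundle. The projections $p_2$ give a commutative square
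\[
\begin{array}{ccc}
\cY_H&\xrightarrow{\ i\ }&\cY\\[2pt]
{\scriptstyle\Pi_H}\big\downarrow&&\big\downarrow{\scriptstyle\Pi}\\[2pt]
BH(k_0)&\xrightarrow{\ \kappa\ }&BG(k_0).
\end{array}
\]
It is $\cW$-equivariant, with trivial action on the lower row.

\begin{lem}\label{lem:basechange}
There is a $\cW$-equivariant isomorphism $j^*\mathsf T_\mu(R\iota_*\Lambda)\cong R\Pi_*\Lambda$.
\end{lem}

\begin{proof}
Factor $p_1$ as $\Hck_G\to\Bun_G\times\Spd C\to\Bun_G$. Pull-back along the second map commutes with $R\iota_*$, because it is an equivalence for both $G$ and $H$ by (F1). The first map is a bundle of flag varieties, so pull-back along it commutes with direct images by smooth base change \cite[Proposition 23.16]{Sch1}. Thus $p_1^*R\iota_*\Lambda$ is the direct image of $\Lambda$ from $\cY'$. Apply $Rp_{2*}$ and restrict to the open substack $BG(k_0)$. The base change maps are natural, hence equivariant.
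\end{proof}

\begin{lem}\label{lem:gysin}
We have $\cY_H=[(H/P^+)^\diamond/H(k_0)]$, and $i$ is a closed immersion. There is a morphism $\mathrm{gys}\colon i_*\Lambda\to\Lambda[2d+2]$ whose pull-back $e\in H^{2d+2}(\cY_H,\Lambda)$ is the class $c_{d+1}(\fn)$ of \eqref{eq:plus}.
\end{lem}

\begin{proof}
Let $\epsilon$ be a uniformizer of $B_{\mathrm{dR}}^+(C)$. Locally, we can trivialize two bundles related by a modification of type $\mu$, in the formal neighborhood of the untilt, so that the modification is $\mu(\epsilon)$. Such pairs of trivializations form a torsor under
\[
\{(h_1,h_2)\in L^+H\times L^+H:\ h_1=\mu(\epsilon)h_2\mu(\epsilon)^{-1}\}.
\]
Write $h_1$ and $h_2$ in block form with respect to the $\mu$-weights of a faithful representation. The $(a,b)$ block of $h_1$ is $\epsilon^{a-b}$ times that of $h_2$. Modulo $\epsilon$, it follows that $h_1\in P^-$, that $h_2\in P^+$, and that the two have the same image in $M$.

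So the fiber of $\mathcal E_1$ at the untilt acquires a reduction to $P^-$, the fiber of $\mathcal E_2$ acquires a reduction to $P^+$, and \emph{the two reductions induce the same $M$-torsor}. Since $\mu$ is minuscule, giving the modification is equivalent to giving either bundle together with its reduction. This is the Bia\l ynicki-Birula isomorphism \cite[Proposition 19.4.2]{SW}. The same statements hold for $G$.

The description by $\mathcal E_2$ gives the formula for $\cY_H$. The description by $\mathcal E_1$ shows that $\Hck_H\to\cY'$ is a base change of the closed immersion
\begin{equation}\label{eq:flags}
[(H/P^-)^\diamond/H^\diamond]\longrightarrow[(G/P_G^-)^\diamond/H^\diamond].
\end{equation}
Hence $\Hck_H\cap\cY$ is closed in $\cY$. On this substack the $H$-bundle $\mathcal E_2$ becomes trivial over $G$. Its Newton cocharacter is therefore trivial, and it is semistable. By (F1), $\cY_H$ is open and closed in $\Hck_H\cap\cY$. So $i$ is a closed immersion.

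The equivariant cycle class of $H/P^-$ in $G/P_G^-$ pulls back to a class of degree $2d+2$ on $\cY$, with supports in $\Hck_H\cap\cY$. Its component supported on $\cY_H$ is a morphism $i_*\Lambda\to\Lambda[2d+2]$, which we call $\mathrm{gys}$. By the self-intersection formula for \eqref{eq:flags}, its pull-back to $\cY_H$ is the top Chern class of the bundle attached to $\fn$ and the $P^-$-reduction. As $\fn$ is inflated from $M$, this class depends only on the induced $M$-torsor. So it is also the class attached to $\fn$ and the $P^+$-reduction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:local}}
The complex $R\Pi_{H*}\Lambda$ computes the cohomology of $H/P^+$ over $C$. Its top cohomology is $\Lambda(-d)$ in degree $2d$, with trivial action of $H(k_0)$. Truncation gives a $\cW$-equivariant map $\mathrm{tr}\colon R\Pi_{H*}\Lambda\to\Lambda(-d)[-2d]$. In the derived category of smooth representations of $H(k_0)$, let $c$ be the composite
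\[
\Lambda\longrightarrow R\Pi_{H*}\Lambda\xrightarrow{\ e\ }R\Pi_{H*}\Lambda[2d+2]\xrightarrow{\ \mathrm{tr}\ }\Lambda[2].
\]
Put $\Gamma=\langle s\rangle$. By proper base change and Lemma~\ref{lem:gysin}, the restriction of $c$ to $\Gamma$ is the $\Gamma$-equivariant integral of $c_{d+1}(\fn)$ over $H/P^+$. So \eqref{eq:plus} gives
\begin{equation}\label{eq:c}
c|_\Gamma=\pm c_1(\nu|_\Gamma)\in H^2(\Gamma,\Lambda).
\end{equation}

The functor $R\kappa_*$ is right adjoint to restriction, so it is the exact functor $\Ind$. Put $\cS=\Ind\Lambda$. Using $R\kappa_*R\Pi_{H*}=R\Pi_*i_*$, define
\begin{align*}
\alpha&\colon\ \cS\longrightarrow R\Pi_*i_*\Lambda\xrightarrow{\ \mathrm{gys}\ }R\Pi_*\Lambda[2d+2],\\
\beta&\colon\ R\Pi_*\Lambda\longrightarrow R\Pi_*i_*\Lambda\xrightarrow{\ \mathrm{tr}\ }\cS(-d)[-2d],
\end{align*}
where the unlabeled arrows are pull-back maps. The composite of $\mathrm{gys}$ with $\Lambda\to i_*\Lambda$ is $i_*(e)$. Hence
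\[
\beta[2d+2]\circ\alpha=\Ind(c)\colon\cS\to\cS[2].
\]
Both arrows in $\beta$ are $\cW$-equivariant. By Lemma~\ref{lem:basechange}, Proposition~\ref{prop:det}(ii) applies to $\beta$. So $\fz=\bD(\sum x_i|\gamma_i|^d\gamma_i)$ satisfies $\fz\circ\Ind(c)=0$. As $\fz$ is central, also $\Ind(c)\circ\fz=0$.

Restrict this identity to $\Gamma$. Compose it on one side with the $\Gamma$-map $f\colon\Lambda\to\cS$, and on the other side with evaluation at $1$, which is the counit $\cS\to\Lambda$. By naturality of the counit and \eqref{eq:c},
\[
(\fz f)(1)\cdot c_1(\nu|_\Gamma)=0\quad\text{in }H^2(\Gamma,\Lambda).
\]
Since $\Gamma$ is cyclic of order $\ell^m$, the Kummer map $c_1\colon\mathrm{Hom}(\Gamma,C^\times)\to H^2(\Gamma,\Z/\ell^m)$ is an isomorphism. Since $\Lambda$ is free over $\Z/\ell^m$, the annihilator of $c_1(\nu|_\Gamma)$ in $\Lambda$ is generated by the order of $\nu(s)$. This order therefore divides $(\fz f)(1)$.

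Finally, $\nu$ is defined over $k$, so $\nu(s)$ is a root of unity in $k$ of order prime to $p$. Its order divides $q_k-1$. As $|\gamma_i|\in q_k^\Z$, we have $\fz\equiv\bD(b)$ modulo $(q_k-1)\fZ$. The theorem follows. \qed

\section{Distribution Relations on Special Cycles}\label{sec:cycles}

We return to the global setting, with $k_0=F_\tau$ and $k=E_w$. Write $\Omega_K=\Omega_\tau\times\Omega^\tau$, where
\[
\Omega_\tau=H(k_0)\backslash\bigl(G_\tau/K_\tau\times T(k_0)\bigr).
\]
The operator $H_a(a)$ acts through the first factor. On a compact subgroup of $\bT(\A_f)$ the character $\nu_w$ takes unit values, and we write $\bar\nu$ for its reduction modulo $w$.

\subsection{Matrix coefficients of $H_a(a)$}
Fix one of the two Hecke actions. For $\omega,\omega'\in\Omega_K$, let $C(\omega,\omega')$ be the coefficient of $\omega$ in $H_a(a)\omega'$.

\begin{prop}\label{prop:matrix}
If $u\in\bT(\A_f)$ fixes $\omega$ and $\omega'$, then the order of $\bar\nu(u)$ divides $C(\omega,\omega')$.
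\end{prop}

\begin{proof}
The coefficient vanishes unless $\omega$ and $\omega'$ agree in $\Omega^\tau$. So we may assume that $\omega,\omega'\in\Omega_\tau$ and $u\in T(k_0)$.

Embed $H$ in $\widetilde G=G\times T$ by $h\mapsto(h,\det h)$. This changes neither $d$ nor $\nu$. Finitely supported functions on $\Omega_\tau$ are smooth functions on $H(k_0)\backslash\widetilde G(k_0)$. The Bernstein center $\widetilde\fZ$ of $\widetilde G(k_0)$ contains $\fZ$ and the translations $\delta_t$ for $t\in T(k_0)$. Write $\star$ for its action by right translation, and $\widetilde\bD_\mu$ for the determinant of Proposition~\ref{prop:det} for $(\widetilde G,\mu)$. By (F4), $\rho_{\pi\boxtimes\chi}=\rho_\pi\otimes(\chi\circ\rec)$. So for $a=\sum n_\gamma\gamma$ we have
\[
\fz:=H_a\Bigl(\sum n_\gamma\delta_{\rec(\gamma)}^{-1}\Bigr)
=\widetilde\bD_\mu\Bigl(\sum n_\gamma\delta_{\rec(\gamma)}^{-1}(1-\gamma)\Bigr).
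\]
Let $\fz^\vee$ be the image of $\fz$ under the involution induced by inversion. It acts on a representation as $\fz$ acts on the contragredient. By (F4), $r_\mu\circ\varphi_{\pi^\vee}\cong r_{\mu^{-1}}\circ\varphi_\pi$, so
\[
\fz^\vee=\widetilde\bD_{\mu^{-1}}\Bigl(\sum n_\gamma\delta_{\rec(\gamma)}(1-\gamma)\Bigr).
\]
In both formulas the coefficients of the argument sum to zero. So Theorem~\ref{thm:local} applies to both $\fz$ and $\fz^\vee$.

The definitions of Section~\ref{sec:prelim} give
\[
C(\omega,\omega')=
\begin{cases}
(\fz\star\mathbf 1_{\omega})(\omega')&\text{for the formal action},\\
(\fz^\vee\star\mathbf 1_{\omega'})(\omega)&\text{for the geometric action}.
\end{cases}
\]
The hypothesis is symmetric in $\omega$ and $\omega'$. So it suffices to treat $(\fz'\star\mathbf 1_{\omega'})(\omega)$ for $\fz'\in\{\fz,\fz^\vee\}$.

Let $\omega=[g,t]$. Since $u$ fixes $\omega$, we have $u=\det h$ for some $h\in H(k_0)\cap gK_\tau g^{-1}$. Fix $\ell\ne p$, and let $s$ be the $\ell$-component of $h$ in the procyclic group that it generates. Then $s$ has finite order, because $K_\tau$ has an open pro-$p$ subgroup. The order of $\nu(s)$ is the $\ell$-part of the order of $\bar\nu(u)$. Moreover $g^{-1}sg\in K_\tau$, and $\det s$ fixes $\omega'$, being a limit of powers of $u$. So the function $f(x)=\mathbf 1_{\omega'}(x\cdot(g,t))$ is fixed by $s$. By Theorem~\ref{thm:local}, the order of $\nu(s)$ divides $(\fz'\star f)(1)=(\fz'\star\mathbf 1_{\omega'})(\omega)$. This holds for every $\ell\neq p$.
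\end{proof}

\subsection{Proofs of Theorems A and B and of Corollary~\ref{cor:ES}}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Write $U_\omega$ and $U'_\omega$ for the stabilizers of $\omega$. We have
\[
\Tr_{U/U'}\mathbf 1_{U'\omega}=[U_\omega:U'_\omega]\,\mathbf 1_{U\omega}.
\]
So a $U$-invariant cycle is a trace if and only if its coefficient at each $\omega$ is divisible by $[U_\omega:U'_\omega]$. By the hypothesis on $U'$, the group $U_\omega/U'_\omega$ is a quotient of $\nu_w(U_\omega)$. Its order therefore divides $\#\bar\nu(U_\omega)$ in $\Z[1/p]$.

The cycle $H_a(a)\xi$ is $U$-invariant, and $C(u\omega,u\omega')=C(\omega,\omega')$ for $u\in U$. Grouping the points $\omega'$ into $U_\omega$-orbits, we find
\[
(H_a(a)\xi)(\omega)=\sum_{\omega'\in U_\omega\backslash\Omega_K}[U_\omega:U_\omega\cap U_{\omega'}]\;C(\omega,\omega')\,\xi(\omega').
\]
The group $\bar\nu(U_\omega\cap U_{\omega'})$ is cyclic, so its order divides $C(\omega,\omega')$ by Proposition~\ref{prop:matrix}. Its index in $\bar\nu(U_\omega)$ divides $[U_\omega:U_\omega\cap U_{\omega'}]$. Hence every term is divisible by $\#\bar\nu(U_\omega)$.
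\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Here $\dim X=2n-1$ and $\dim Y=n-1$. Since $\nu=\det^{-1}$, the character $\nu_w$ is injective on $T(F_\tau)$. The groups $U(\fc)$ and $U(\fc\tau^m)$ are products of local factors that agree away from $\tau$, so Theorem~\ref{thmB} applies to them.

The group $U(\fc)/U(\fc\tau^m)$ surjects onto $\Gal(E(\fc\tau^m)/E(\fc))$. If the kernel has order $N$, then $\cZ(H_a(a)\xi)$ is the Galois trace of $N\cZ(\xi')$. The extension is totally ramified above $w$, so this is also the local trace. The last assertion follows from the divisibility criterion in the previous proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ES}]
The module $\Z_{(\ell)}[\Omega_K]$ is the restricted tensor product of the modules $\Z_{(\ell)}[\Omega_\tau]$. By linearity, we may assume that $\xi=\bigotimes\xi_{\tau,0}$ is the indicator function of a $U(\fc)$-orbit. Let $U_{\tau,j}$ be the component of $U(\fc\tau^j)$ at $\tau\nmid\ell$. The proof of Theorem~\ref{thmB}, applied to $\Omega_\tau$, gives $\xi_{\tau,1}$ with
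\[
\Tr_{U_{\tau,0}/U_{\tau,1}}\xi_{\tau,1}=H_{a_\tau}(a_\tau)\xi_{\tau,0}.
\]
For $j>1$ put $\xi_{\tau,j}=[U_{\tau,1}:U_{\tau,j}]^{-1}\xi_{\tau,1}$. This is allowed because the index is a power of the residue characteristic. Let $N_\fm$ be the order of the kernel of $U(\fc)/U(\fc\fm)\to\Gal(E(\fc\fm)/E(\fc))$. The cycles $y_\fm=N_\fm\cZ(\bigotimes_\tau\xi_{\tau,\mathrm{ord}_\tau\fm})$ have the required traces.
\end{proof}

\subsection{A counterexample without the hypotheses}\label{sec:sharp}
Take $F=\Q$, and embed $H=\U(1,1)$ diagonally in $G=H^r$ with $r\ge3$. For $r=3$ the dimension condition holds, but \eqref{eq:nu} shows that $\nu$ is trivial. For $r>3$ we have $\dim X>2\dim Y+1$. Let $p\ge r$ be a split prime such that $p-1$ has an odd prime factor $\ell$. Take $K_p=\GL_2(\Z_p)^r$, $U=\Z_p^\times$ and $U'=1+p\Z_p$. We show that the relation fails for the formal action and $a=\Fr_w$.

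A square in $U$ is the determinant of a scalar matrix, so it acts trivially on $\Omega_K$. Hence $U$-orbits have at most two elements, and every trace is divisible by $\ell$.

Map $\Omega_K$ to the set of $r$-tuples of vertices of the tree of $\PGL_2(\Q_p)$, taken modulo automorphisms of the tree. Then $H_w(\Fr_w)$ descends to a polynomial $Q$ in the $r$ adjacency operators $A_i$, and
\[
Q(x_1+x_1^{-1},\dots,x_r+x_r^{-1})\equiv\prod_{\pm}(1-x_1^{\pm1}\cdots x_r^{\pm1})\not\equiv0\pmod\ell .
\]
For a vector $v$ of positive integers, let $[v]$ be the class of a tuple whose entries lie on distinct branches at a common vertex, at distances $v_1,\dots,v_r$. These classes are distinct because $r\ge3$. For large $v_i$ we have $A_i[v]=p[v+e_i]+[v-e_i]$. It follows that $Q[v]\not\equiv0\pmod\ell$ when all $v_i$ are large. So if $\xi$ is the $U$-orbit of a lift of $[v]$, then $H_w(\Fr_w)\xi$ is not a trace.

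\section{Exact Euler Factors}\label{sec:euler}

We now prove Theorem~\ref{thmC}. We omit the index $\tau$, and write $G$ and $H$ for the groups of points over $k_0=F_\tau$. Let $\cO$ be the ring of integers of $k_0$ and $\varpi$ a uniformizer.

\subsection{Split places}
Here $G=\GL_{n+1}(k_0)\times\GL_n(k_0)$, $H=\GL_n(k_0)$, $U_0=\cO^\times$ and $U_1=1+\varpi\cO$. On $U_0$-invariant cycles, $\Fr_w$ acts as $\varpi^{-1}$. We use zeta integrals, as Lai and Skinner \cite{LS} do for unramified $\pi$. Groutides \cite{Gro} proved an integrality statement of the same kind as Lemma~\ref{lem:upper} for $\GL_2\times\GL_2$.

Let $N\subset H$ be the upper unipotent subgroup. Choose Haar measures on $H^1$ and $N$ for which open pro-$p$ subgroups have volume in $p^\Z$. Normalize $\vol(U_1)=\vol(K)=1$, and give $H$ the measure induced by those of $H^1$ and $k_0^\times$. Let $\psi$ be an additive character of conductor $\cO$, and let $v\mapsto\Wh_v$ be the Whittaker model of $\pi$ for $(\psi,\psi^{-1})$. Put
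\[
Z(v)=\int_{N\backslash H}\Wh_v(h)\,z^{\val\det h}\,dh,\qquad
I(\xi,v)=\int_{H^1\backslash G}\xi(g)\,Z(gv)\,dg .
\]
By \cite{JPSS}, $\Wh_v$ has compact support modulo $N$ on each level set of $\val\det$ in $H$, and the Laurent series $Z(v)$ span $P_\pi(z)^{-1}\Ql[z^{\pm1}]$. For $t\in k_0^\times$ we have $I(t\xi,v)=z^{-\val t}I(\xi,v)$.

Periods of $U_0$-invariant cycles vanish for ramified characters. For an unramified character, multiplicity one \cite{AGRS} shows that $\lambda$ is a multiple of a specialization of $P_\pi(z)Z$. So two $U_0$-invariant cycles are $\pi$-equivalent if they define the same function $I(\xi,\cdot)$ on $\pi^K$.

Let $\mathcal L$ be the $\Zl$-span of the linear forms $v\mapsto\Wh_v(g)$ on $\pi^K$, for $g\in G$.

\begin{lem}\label{lem:upper}
If $\xi$ is $U_0$-invariant, every coefficient of the series $I(\xi,\cdot)$ lies in $(q-1)\mathcal L$.
\end{lem}

\begin{proof}
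We may assume that $\xi$ is the indicator function of the $U_0$-orbit of $H^1gK$. Put $K_g=H\cap gKg^{-1}$. The support of $\xi$ in $H^1\backslash G$ has volume $(q-1)/\vol(K_g)$. Decomposing $N\backslash H$ into $K_g$-orbits gives
\[
I(\xi,v)=(q-1)\sum_{h\in N\backslash H/K_g}\frac{\Wh_v(hg)\,z^{\val\det h}}{\vol(N\cap hK_gh^{-1})}.
\]
The denominators are powers of $p$. Since $\pi^K$ is finite-dimensional, each power of $z$ receives only finitely many non-zero terms.
\end{proof}

\begin{lem}\label{lem:lower}
Every element of $\mathcal L[z^{\pm1}]$ equals $I(\xi',\cdot)$ for some $U_1$-invariant local cycle $\xi'$.
\end{lem}

\begin{proof}
Translation by $\varpi^{-1}$ multiplies $I$ by $z$, and averaging over the pro-$p$ group $U_1$ does not change $I$. So it suffices to realize the form $v\mapsto\Wh_v(g)$ by some local cycle. For $y\in G$, the cycle $\vol(H^1\cap yKy^{-1})\mathbf 1_{H^1yK}$ realizes $v\mapsto Z(yv)$. So it suffices to find $\Theta\in\Zl[G]$ with $Z(\Theta gv)=\Wh_v(g)$ for all $v\in\pi^K$.

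We use Howe's vectors. Choose $m\ge1$ such that $gKg^{-1}$ contains the principal congruence subgroup of $G$ of level $\varpi^m$. Consider the pro-$p$ group
\[
J=\{x\in\GL_{n+1}(k_0):x_{ab}-\delta_{ab}\in\varpi^{m(1+2a-2b)}\cO\text{ for all }a,b\}
\]
and its character $\psi_J(x)=\psi(\sum_a x_{a,a+1})$. We have $J=J^+J^-$, where $J^+$ is upper unipotent and $J^-$ is lower triangular. The group $J^-$ fixes $gv$. Hence
\[
v'=\vol(J^+)^{-1}\int_{J^+}\psi_J(x)^{-1}\,xgv\,dx
\]
transforms under $J$ by $\psi_J$, and $\Wh_{v'}(1)=\Wh_v(g)$. Also $v'=\Theta_0gv$ for some $\Theta_0\in\Zl[G]$ independent of $v$.

We claim that if $y\in\GL_r(k_0)$ with $r\le n$, and $\Wh_{v'}(y,y')\ne0$ for some $y'$, then $y\in N(J^-\cap\GL_r)$. Translate on the right by the element of $J^+$ with entries $x_1,\dots,x_r$ above the diagonal in column $r+1$, and no other off-diagonal entries. This gives
\[
\psi\Bigl(\sum_a y_{ra}x_a\Bigr)=\psi(x_r)\qquad\text{for all }x_a\in\varpi^{-m(1+2r-2a)}\cO .
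\]
So the last row of $y$ is the last row of some $x\in J^-\cap\GL_r$. Then $yx^{-1}\in N\GL_{r-1}(k_0)$, and the claim follows by induction on $r$.

The group $J^-\cap\GL_n$ also fixes $v'$ when it acts through the second factor of $G$. So the restriction of $\Wh_{v'}$ to $H$ is $\Wh_v(g)$ times the indicator function of $N(J\cap\GL_n)$. The volume of this set in $N\backslash H$ is a power of $p$. Dividing $\Theta_0$ by this volume gives $\Theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}(i)]
The series $I(P_\pi(\Fr_w)\xi,\cdot)=P_\pi(z)I(\xi,\cdot)$ is a Laurent polynomial. By Lemma~\ref{lem:upper} it lies in $(q-1)\mathcal L[z^{\pm1}]$. By Lemma~\ref{lem:lower} it equals $(q-1)I(\xi',\cdot)=I(\Tr_{U_0/U_1}\xi',\cdot)$ for some $U_1$-invariant $\xi'$.
\end{proof}

\subsection{Inert places}

\begin{proof}[Proof of Theorem~\ref{thmC}(ii)]
Here $H^1=1$, $H=U_0$ and $[U_0:U_1]=q+1$. Let $K_0\subset\U(V)$ be the stabilizer of the sum of the two self-dual lattices. The map from $\U(V)$ to its adjoint group $\PGL_2$ induces a surjection $K_0\to\PGL_2(\F_q)$. It sends $\U(W)$ onto a non-split torus $S$ of order $q+1$.

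Let $\theta$ be a character of $S$ of order $\ell$, and let $\sigma$ be the associated cuspidal representation of $\PGL_2(\F_q)$. Its character is $q-1$ at the identity, $-1$ at non-trivial unipotent elements, $-\theta(t)-\theta(t)^{-1}$ at conjugates of $t\in S\setminus\{1\}$, and $0$ elsewhere. Hence $\sigma^S$ is a line. Modulo the maximal ideal $\fm_\ell$ of $\Zl$, these values give
\[
\operatorname{tr}\sigma(g)\equiv\#\mathbb P^1(\F_q)^g-2 .
\]
The torus $S$ acts simply transitively on $\mathbb P^1(\F_q)$. So for every $g$,
\begin{equation}\label{eq:char}
\sum_{t\in S}\operatorname{tr}\sigma(gt)\equiv(q+1)-2(q+1)\equiv0\pmod{\fm_\ell}.
\end{equation}

Let $\pi_V$ be the supercuspidal representation compactly induced from $\sigma$ on $K_0$, and put $\pi=\pi_V\boxtimes1$. The representation $\pi_V$ occurs in the pull-back of the depth zero supercuspidal representation of $\PGL_2(k_0)$ attached to $\theta$. So inertia acts on $\rho_\pi$ by $\theta\oplus\theta^{-1}$, and the Euler factor of $\pi$ is $1$.

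Let $K$ be the product of the preimage of $S$ in $K_0$ with $\U(W)$. It contains $H$, so $\xi=\mathbf 1_K$ is $U_0$-invariant. Let $v$ span $\sigma^S\subset\pi^K$. Let $\lambda$ be the $H$-invariant form obtained by evaluating at $1$ and projecting to $\sigma^S$, normalized by $\lambda(v)=1$. The function $\lambda(gv)$ is supported on $K_0\times\U(W)$, where it equals $(q+1)^{-1}\sum_{t\in S}\operatorname{tr}\sigma(gt)$.

With $\vol(K)=1$, the period \eqref{eq:period} of $\xi$ is $1$. The period of $\Tr_{U_0/U_1}\xi'$ is $q+1$ times that of $\xi'$, so it lies in $\fm_\ell$ by \eqref{eq:char}. Hence $\xi$ is not $\pi$-equivalent to a trace.
\end{proof}

\begin{thebibliography}{BZSV}

\bibitem[AGRS]{AGRS} A.~Aizenbud, D.~Gourevitch, S.~Rallis and G.~Schiffmann, \emph{Multiplicity one theorems}, Ann. of Math. \textbf{172} (2010).

\bibitem[BBJ]{BBJ} R.~Boumasmoud, E.~H.~Brooks and D.~Jetchev, \emph{Horizontal distribution relations for special cycles on unitary Shimura varieties: split case}, arXiv:1611.09425.

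\bibitem[Bou]{Bou} R.~Boumasmoud, \emph{General horizontal norm compatible systems on unitary Shimura varieties}, arXiv:2106.12540.

\bibitem[BZSV]{BZSV} D.~Ben-Zvi, Y.~Sakellaridis and A.~Venkatesh, \emph{Relative Langlands duality}, arXiv:2409.04677.

\bibitem[CFL]{CFL} L.~Cai, Y.~Fan and S.~Lai, \emph{Euler systems and relative Satake isomorphism}, arXiv:2410.18392.

\bibitem[EG]{EG} D.~Edidin and W.~Graham, \emph{Localization in equivariant intersection theory and the Bott residue formula}, Amer. J. Math. \textbf{120} (1998).

\bibitem[FS]{FS} L.~Fargues and P.~Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.

\bibitem[Gro]{Gro} A.~Groutides, \emph{Integrality of $\mathrm{GL}_2\times\mathrm{GL}_2$ Rankin--Selberg integrals for ramified representations}, arXiv:2501.16972.

\bibitem[GS]{GS} A.~Graham and S.~W.~A.~Shah, \emph{Anticyclotomic Euler systems for unitary groups}, Proc. Lond. Math. Soc. \textbf{127} (2023).

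\bibitem[Hub]{Hub} R.~Huber, \emph{\'Etale cohomology of rigid analytic varieties and adic spaces}, Vieweg, 1996.

\bibitem[Jet]{Jet} D.~Jetchev, \emph{Hecke and Galois properties of special cycles on unitary Shimura varieties}, arXiv:1410.6692.

\bibitem[JPSS]{JPSS} H.~Jacquet, I.~Piatetski-Shapiro and J.~Shalika, \emph{Rankin--Selberg convolutions}, Amer. J. Math. \textbf{105} (1983).

\bibitem[Kos]{Kos} T.~Koshikawa, \emph{Eichler--Shimura relations for local Shimura varieties}, arXiv:2106.10603.

\bibitem[Laf]{Laf} V.~Lafforgue, \emph{Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands globale}, J. Amer. Math. Soc. \textbf{31} (2018).

\bibitem[Loe]{Loe} D.~Loeffler, \emph{Spherical varieties and norm relations in Iwasawa theory}, arXiv:1909.09997.

\bibitem[LS]{LS} S.~Lai and C.~Skinner, \emph{Anti-cyclotomic Euler system of diagonal cycles}, arXiv:2408.01219.

\bibitem[LW]{LW} S.~Liu and Z.~Wang, \emph{Higher period integrals and derivatives of $L$-functions}, preprint, 2025.

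\bibitem[Sch1]{Sch1} P.~Scholze, \emph{\'Etale cohomology of diamonds}, arXiv:1709.07343.

\bibitem[Sch2]{Sch2} P.~Scholze, \emph{Geometrization of the local Langlands correspondence, motivically}, arXiv:2501.07944.

\bibitem[Sha1]{Sha1} S.~W.~A.~Shah, \emph{Explicit Hecke descent for special cycles}, arXiv:2310.01677.

\bibitem[Sha2]{Sha2} S.~W.~A.~Shah, \emph{On constructing zeta elements for Shimura varieties}, arXiv:2409.03517.

\bibitem[SW]{SW} P.~Scholze and J.~Weinstein, \emph{Berkeley lectures on $p$-adic geometry}, Ann. of Math. Studies \textbf{207}, Princeton, 2020.

\bibitem[Wan]{Wan} Z.~Wang, \emph{Special cycle on shtukas and categorical trace}, arXiv:2509.05526.

\bibitem[Zha]{Zha} R.~Zhao, \emph{Special cycles on orthogonal Shimura varieties}, arXiv:2111.07475.

\end{thebibliography}

\end{document}
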